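\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cSu}{\mathcal S_{ulsc}}
\newcommand{\cSt}{\mathcal S_{neck}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Length}{\operatorname{Length}}
\newcommand{\eps}{\epsilon}
\newcommand{\step}[1]{\smallskip\noindent\underline{#1}.}
\renewcommand{\thepart}{\Roman{part}}

\begin{document}

\title[Fixed genus]{Limits of embedded minimal surfaces of fixed genus;
A short proof of the structure theorems}
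\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Colding and Minicozzi showed that embedded minimal surfaces of fixed genus in
expanding balls of $\RR^3$ converge to parallel planes when their curvature
blows up. They do so either as double spiral staircases or as graphs joined by
small necks. We give a short proof of these theorems, starting from the theory
of disks.

We prove first that the limit is flat, for every genus and every kind of singular
point at once. This is done by estimating the Dirichlet energy of the height
function on a leaf. The no mixing theorem and the two structure theorems are
then short corollaries.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is the compactness theory of \cite{CM5} for embedded
minimal surfaces that are not simply connected. We assume the results of
Colding and Minicozzi on disks, as \cite{CM5} does, but no result of \cite{CM5}
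itself.

Fix $g\ge0$. Call a sequence \emph{admissible} if it consists of compact
embedded minimal surfaces $\Sigma_j\subset B_{R_j}\subset\RR^3$ of genus at most
$g$, with $\partial\Sigma_j\subset\partial B_{R_j}$ and $R_j\to\infty$. Its
\emph{singular set} $\cS$ is the set of $y$ such that
$\sup_{B_s(y)\cap\Sigma_j}|A|^2\to\infty$ for all $s>0$. After passing to a
subsequence, the curvature is locally bounded off $\cS$, and $\cS$ splits into
two parts:
\begin{itemize}
\item $y\in\cS$ is in $\cSu$ if some ball about $y$ meets every $\Sigma_j$ in
disks. (ULSC stands for uniformly locally simply connected.)
\item $y$ is in $\cSt$ if there are non-contractible curves in $\Sigma_j$ that
shrink to $y$.
\end{itemize}
Shrinking a helicoid gives a line of ULSC points, and shrinking a catenoid gives
one neck point. The no mixing theorem says that the two phenomena essentially
exclude each other.

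\begin{Thm}\label{t:mix}
Every admissible sequence has a subsequence for which either $\cSu=\emptyset$
or $\cSt$ has at most $g$ points. In particular, for planar domains one of the
two sets is empty.
\end{Thm}

In both cases the limit is flat. This is the central statement.

\begin{Thm}\label{t:flat}
Let $\Sigma_j$ be admissible with $\sup_{B_1\cap\Sigma_j}|A|^2\to\infty$. After
a rotation and passing to a subsequence, there are a lamination $\cL$ of $\RR^3$
by horizontal planes and a nonempty closed set $\cS$ in the union of its leaves
such that:
\begin{enumerate}
\item[(A)] $\Sigma_j\setminus\cS\to\cL\setminus\cS$ in $C^\alpha$ for every
$\alpha<1$.
\item[(B)] The curvature blows up at each point of $\cS$.
\end{enumerate}
\end{Thm}

The next two theorems describe the surfaces themselves. Both pictures occur as
limits of the Riemann examples.

\begin{Thm}\label{t:ulsc}
In Theorem \ref{t:flat}, suppose that $\cSu\neq\emptyset$. Then $\cL$ is the
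foliation by all horizontal planes, $\cSt$ has at most $g$ points, and $\cS$ is
the union of $\cSt$ and one or two lines. Moreover:
\begin{enumerate}
\item[($C_{ulsc}$)] On a compact set disjoint from $\cS$, and for $j$ large,
$\Sigma_j$ consists of two multi-valued graphs that form a double spiral
staircase about each line. If there are two lines, the staircases have opposite
handedness, so a path around both lines closes up.
\item[($D_{ulsc}$)] The lines are vertical.
\end{enumerate}
If $g=0$ and, for some $R$, each $B_R\cap\Sigma_j$ has a component that is not a
disk, then there are two lines.
\end{Thm}

\begin{Thm}\label{t:neck}
In Theorem \ref{t:flat}, suppose that $\cSu=\emptyset$. Then the subsequence can
be chosen so that:
\begin{enumerate}
\item[($C_{neck}$)] For each $y\in\cS$ there are graphs in $\Sigma_j$ that
converge smoothly to $\{x_3=x_3(y)\}$ away from at most $g+2$ points of $\cS$.
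If $g=0$, these points are $y$ and at most one other, so the graphs are annuli
or pairs of pants.
\end{enumerate}
\end{Thm}

For $g=0$ these are the four main theorems of \cite{CM5}. For $g>0$ that paper
sorts the singular points slightly differently; see Remark \ref{r:genus}.

\subsection{Plan of the proof}
In \cite{CM5}, flatness comes last. The ULSC case, a general compactness theorem
and the no mixing theorem are proven first. Along the way, three flux arguments
deal with spiraling, complete and incomplete leaves, and each needs a
description of the ends of the leaf. Positive genus is then treated by
revisiting every step. We reverse this order.

Part \ref{p:disks} recalls the results on disks. In Part \ref{p:walls} we show
that each singular point lies in a \emph{wall}, which is a plane in the limit
that nothing can cross. We also prove a lemma that cuts the surfaces along curves
of bounded length. It needs only the alternative that the place where we cut
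does or does not meet a wall.

In Part \ref{p:flat} we show that there is no leaf between the walls. On such a
leaf, the short cuts force the Dirichlet energy of $x_3$ to vanish. There are
two cases, according to whether or not the leaf's slab has small necks near the
bottom wall. In the first we cut along a single barrier. In the second the low
sheets can be numbered, and we use a logarithmic cutoff in the two variables
(number of the sheet, $\log r$). The ends of the leaf are never analyzed.

Part \ref{p:str} deduces the other three theorems from the fact that a spiral
cannot stop. The genus enters only through a few counting arguments, so all $g$
are treated together. The facts needed about stable surfaces are proven in
Appendix \ref{a:stable}.

\subsection{Earlier work}
To our knowledge, \cite{CM5} has been the only proof of these theorems. The
later structure theory of Meeks, P\'erez and Ros \cite{MPR2}, \cite{MPR3} builds
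on it, and we do not use that theory.

Several ideas come from \cite{CM5}: placing stable barriers at necks and
ordering them by height, cutting repeatedly to reach a ULSC piece, blowing up on
the scale of the topology, descending stability from a cover, and contradicting
positive flux with short curves. For disks, spiraling into a plane was ruled out
by a flux argument in \cite{CM7}. Non-flat leaves in a slab were studied by Meeks
and Rosenberg \cite{MR}. The superharmonic function in \eqref{e:log} is due to
Collin, Kusner, Meeks and Rosenberg \cite{CKMR}. The link between handedness and
genus appears in \cite{CM5} and \cite{MPR2}. Lemma \ref{l:point} goes back to
Gulliver and Lawson \cite{GL}, and we follow the proof in \cite{MPR1}. Lemma
\ref{l:rem}(1) is an easy special case of the main theorem of \cite{MPR1}; see
also \cite{Me3}.

What is new is the order of the argument, the cutting lemma (Lemma \ref{l:cut}),
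the energy estimates of Part \ref{p:flat}, and the derivation of the structure
theorems from flatness.

\subsection{Conventions}
Write $x=(z,x_3)$ with $z\in\RR^2$ and $r=|z|$. Extrinsic balls, intrinsic balls
and disks in $\RR^2$ are denoted by $B$, $\cB$ and $D$. We pass to subsequences
freely, and we perturb radii and heights to get transversality. Homology has
coefficients in $\ZZ/2$. A minimal surface is \emph{stable} if its two-sided
cover is stable.

A \emph{sheet} is a piece of a surface that is a graph with bounded gradient.
When a sheet of an embedded surface is continued around a closed curve, it
either closes up or \emph{spirals} monotonically. A spiral in a compact surface
cannot go on forever with bounded gradient.

By the convex hull property, a compact minimal surface lies in the convex hull of
its boundary. In particular, a short non-contractible simple loop can be
null-homologous only if it bounds a small subsurface of positive genus.

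\part{Results for disks}\label{p:disks}

This part lists the results that we quote and records two elementary
inequalities.

\section{The chord-arc bound and the one-sided curvature estimate}

For $x$ in a minimal surface, let $\inj(x)\in(0,\infty]$ be half the infimum of
the lengths of the non-contractible loops based at $x$. This function is
$1$-Lipschitz. Suppose that $\cB_s(x)$ is relatively compact in the interior of
the surface. Since the curvature is non-positive, $\cB_s(x)$ is a disk if
$s\le\inj(x)$. If $s>\inj(x)$, the infimum is attained by a simple geodesic
loop.

\begin{Thm}\label{t:ca}
(\cite{CY}, Proposition 1.1.) There is $\delta_1>0$ such that if $\cB_s(x)$ lies
in the interior of an embedded minimal disk, then the component of that disk in
$B_{\delta_1s}(x)$ containing $x$ lies in $\cB_{s/2}(x)$.
\end{Thm}

\begin{Thm}\label{t:os}
(\cite{CM4}, Corollary 0.4.) There are $c>1$ and $\eps>0$ as follows. Let
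$\Sigma,\Sigma'\subset B_{cs}$ be disjoint embedded minimal surfaces with
boundaries in $\partial B_{cs}$, both meeting $B_{\eps s}$. If $\Sigma$ is a
disk, then $|A|\le1/s$ on each component of $B_s\cap\Sigma$ that meets
$B_{\eps s}$.
\end{Thm}

Taking $\Sigma'$ to be a plane and applying the gradient estimate gives the
following.

\begin{Cor}\label{c:grad}
There are $\eps_1,C>0$ as follows. Let $\cB_s(x)\subset\{x_3>0\}$ be a relatively
compact ball in an embedded minimal surface, with $s\le\inj(x)$ and
$x_3(x)\le\eps_1s$. Then $x$ lies in a sheet over $D_{\eps_1s}(z)$, and at $x$ we
have $|A|\le C/s$ and $|\nabla x_3|\le Cx_3/s$.
\end{Cor}

The next theorem is the local description of disks with large curvature. It
combines Theorem \ref{t:os} with Theorem 5.8 of \cite{CM2} and Corollary I.1.9
and Proposition II.1.3 of \cite{CM4}.

\begin{Thm}\label{t:loc}
Suppose that $\Sigma_j$ converges to a lamination off $\cS$, and let $p\in\cSu$.
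There is a ball $B$ about $p$ such that:
\begin{enumerate}
\item[(D1)] For each small $s$ and $j$ large, only one component of
$B_s(p)\cap\Sigma_j$ meets $B_{\eps s}(p)$, and it is a disk. Here $\eps>0$ is
universal.
\item[(D2)] Each $p'\in B\cap\cS$ lies in a smooth minimal graph $\Delta_{p'}$
that separates $B$ and meets $\cS$ only at $p'$. These graphs are disjoint and
have uniformly bounded curvature. The set $\Delta_{p'}\setminus\{p'\}$ lies in a
leaf and is a limit of at least two sheets. The set $B\cap\cS$ lies in a cone of
fixed angle with vertex $p'$ and axis normal to $\Delta_{p'}$.
\item[(D3)] Over each small annulus about $p$ in $\Delta_p$, and for $j$ large,
the part of $\Sigma_j$ within a fixed distance of $\Delta_p$ consists of exactly
two multi-valued graphs. They spiral together all the way through this
neighborhood.
\end{enumerate}
\end{Thm}

Thus one turn around $p$ moves a sheet two places up or down. The sign is the
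\emph{handedness} of $p$.

We quote two more theorems. The second is used only in Part \ref{p:str}, after
Theorem \ref{t:flat} has been proven.

\begin{Thm}\label{t:wh}
(\cite{Wh}, Theorem 1.1.) Properly embedded minimal surfaces in an open set,
with locally bounded area and genus, subconverge to a smooth embedded minimal
surface. The convergence is smooth along each component of multiplicity one.
\end{Thm}

\begin{Thm}\label{t:me}
(\cite{Me1}, \cite{Me2}.) Suppose that, in an open set, a ULSC sequence converges
to a minimal foliation away from a transverse Lipschitz curve along which the
curvature blows up. Then the curve is $C^{1,1}$ and orthogonal to the leaves.
\end{Thm}

\section{Two logarithms}

On any minimal surface in $\RR^3$,
\begin{equation}\label{e:log}
\Delta\log|x-p|\ge0\,,\qquad
\Delta\log|z-z_0|\le\frac{|\nabla x_3|^2}{|z-z_0|^2}\,.
\end{equation}
Since $x_3$ is harmonic, $\log|z-z_0|-x_3^2/\delta^2$ is superharmonic where
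$|z-z_0|\ge\delta$.

\begin{Lem}\label{l:spread}
Given $N$, $R\ge1$ and $0<\delta<1$, there is $\eps>0$ as follows. Let
$Q\subset B_{200R}$ be a compact minimal surface and let
$p_1,\dots,p_N\in B_{200R}$.
\begin{enumerate}
\item If $\partial Q\subset\bigcup B_\eps(p_i)$, then
$Q\subset\bigcup B_\delta(p_i)$.
\item Suppose that $Q\subset\{|x_3|\le\delta\}$, that
$\partial Q\subset\{r=100R\}\cup\bigcup B_\eps(p_i)$, and that $Q$ has a point in
$\{r\le2R\}\setminus\bigcup B_\delta(p_i)$. Then $Q$ has a point over
$D_\delta(z_0)$ for each $z_0\in D_R$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), apply the maximum principle to $\sum\log|x-p_i|$. If (2) fails for
$z_0$, then
\[
\log|z-z_0|-x_3^2/\delta^2-\kappa\sum\log|x-p_i|
\]
is superharmonic on $Q$ for $\kappa>0$. It is at most $\log3R+O(\kappa)$ at the
given point and at least $\log99R-1-O(\kappa)$ on $\{r=100R\}$. Fix $\kappa$
small. If $\eps$ is small, the function is very large on the rest of
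$\partial Q$. This contradicts the minimum principle.
\end{proof}

\part{The singular set and the walls}\label{p:walls}

In this part $\Sigma_j$ is any admissible sequence. The main results are
Proposition \ref{p:wall}, which puts a plane through each singular point, and
the cutting lemma, Lemma \ref{l:cut}.

\section{Small loops}

Pass to a subsequence so that $\Sigma_j$ converges as a set to a closed set $X$.
Arrange also that, in each rational ball, $\sup|A|$, $\inf\inj$ and the area have
limits in $[0,\infty]$. Let $Z$ be the closed set of points where the area tends
to infinity in every neighborhood. By Proposition B.1 of \cite{CM4}, we may
assume that $\Sigma_j$ converges in $C^\alpha$ to a minimal lamination $\cL'$ of
$\RR^3\setminus\cS$. Further subsequences do not change these objects.

By Theorem \ref{t:ca}, $\cSt$ is the closed set of points where $\inf\inj\to0$ in
every neighborhood, and $\cSu=\cS\setminus\cSt$. So each $y\in\cSt$ has
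\emph{small loops}: simple non-contractible loops in $\Sigma_j$ that tend to $y$
and whose lengths tend to zero. A neck point is \emph{isolated} if it is
isolated in $\cSt$.

A \emph{smooth limit} is a minimal surface that is locally the smooth limit,
along a subsequence, of minimal surfaces each of which is contained in
$\Sigma_j$ or disjoint from it. By Theorem \ref{t:os}, no smooth limit passes
through a point of $\cSu$.

\begin{Lem}\label{l:ext}
Let $\beta:[0,1)\to\RR^3$ be a path of finite length that ends at
$q\notin\cSu$. Suppose that it lies in a smooth limit of pieces of $\Sigma_j$,
and let $\beta_j$ be its lifts to these pieces. Along a subsequence, one of the
following holds:
\begin{enumerate}
\item[(a)] The $\beta_j$ lead to small loops at $q$.
\item[(b)] The $\beta_j$ lead into disks in $\Sigma_j$ that converge smoothly to
a disk through $q$.
\end{enumerate}
\end{Lem}

\begin{proof}
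We may assume that $q\in\cSt$ and that $\inj(\beta_j(t))$ converges for each $t$.
If the limit tends to $0$ as $t\to1$, then (a) holds. Otherwise, by Theorem
\ref{t:ca}, for $t$ near $1$ the point $\beta_j(t)$ lies in a disk component of
$B_s(q)\cap\Sigma_j$, with $s$ independent of $t$. The small loops at $q$ lie in
another component, so Theorem \ref{t:os} gives (b).
\end{proof}

\section{Barriers at necks}

Cut $\Sigma_j$ along small loops at finitely many distinct points. A
\emph{piece} is the closure in $\Sigma_j$ of a union of the resulting
components. The loops in its boundary form its \emph{inner boundary}.

\begin{Lem}\label{l:bar}
Let $Q_j$ be pieces whose inner boundaries tend to a finite set $F$. Suppose that
the boundary loop $\gamma_j$ at some $q\in F$ is not null-homologous in
$\Sigma_j$. Along a subsequence, there are stable surfaces $\Gamma_j$ with
$\partial\Gamma_j=\partial Q_j$ such that:
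\begin{enumerate}
\item Each component of $\Gamma_j\setminus\partial\Gamma_j$ is either disjoint
from $\Sigma_j$ or is a component of $\Sigma_j\setminus\partial Q_j$.
\item $\Gamma_j$ contains graphs $G_j$ that converge, away from $F$, to a plane
through $q$. They are joined to $\gamma_j$ by paths in $\Gamma_j$ that shrink to
$q$.
\item For several disjoint pieces, the $\Gamma_j$ can be chosen disjoint.
\end{enumerate}
\end{Lem}

\begin{proof}
The surface $\Sigma_j$ divides the ball into two closed mean convex regions
$\Omega^\pm$, possibly disconnected. By Mayer--Vietoris, the map
$H_1(\Sigma_j)\to H_1(\Omega^+)\oplus H_1(\Omega^-)$ is injective. So $\gamma_j$
does not bound in one of the two regions, say $\Omega$.

Let $\Gamma_j$ minimize area among surfaces in $\Omega$ that enclose a region
together with $Q_j$. It is embedded and stable, and (1) is the strong maximum
principle; see \cite{HS}, \cite{MY}. For (3), minimize for one piece at a time,
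each time deleting the enclosed region from $\Omega$. What remains is still mean
convex.

By \cite{Sc1}, a subsequence of the $\Gamma_j$ converges to a lamination of
$\RR^3\setminus F$. By Lemmas \ref{l:cover} and \ref{l:rem}, its leaves are
parallel planes, punctured at the points of $F$ that they contain.

Fix a small $\delta>0$. Since $\gamma_j$ does not bound in $\Omega$, the
component of $B_\delta(q)\cap\Gamma_j$ containing it reaches
$\partial B_\delta(q)$. A leaf whose plane misses $q$ is approximated in
$B_\delta(q)$ by disk components. So our component converges to a subset of the
plane $P$ through $q$ that is parallel to the leaves.

Continue one of its sheets over $P\setminus F$. If the sheet spiraled around a
point of $F$, it would pass through a nearby parallel plane that misses $F$.
There all sheets close up, so this is impossible. Hence the sheet is a graph.
Letting $\delta\to0$ slowly gives (2).
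\end{proof}

Suppose that the lemma is applied to three disjoint pieces. The three graphs are
disjoint, so their limit planes are parallel and the graphs are ordered:
\begin{equation}\label{e:order}
G^1_j<G^2_j<G^3_j\,.
\end{equation}
Each graph, together with small balls about its punctures, separates any fixed
large ball.

\begin{Lem}\label{l:few}
Let $\gamma^1_j,\dots,\gamma^N_j$ be small loops at distinct points
$q_1,\dots,q_N$. Suppose that they are joined to a common point of $\Sigma_j$ by
paths in $\Sigma_j$ that stay in a fixed ball. Suppose also that the $i$-th path
stays a definite distance from $q_l$ for $l\ne i$. Then $N\le g+2$.
\end{Lem}

\begin{proof}
Stop each path when it first reaches its loop, and cut along all the loops. The
paths lie in one component $U$. Let $Q^1,\dots,Q^m$ be the other components that
adjoin a loop. Each loop has $U$ on at least one side, so the $Q^a$ have disjoint
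closures, and
\[
g\ge N-m+\sum\operatorname{genus}(Q^a)\,.
\]
If $Q^a$ does not reach $\partial\Sigma_j$, then by Lemma \ref{l:spread}(1) it is
bounded by a single loop, and so it has positive genus. Thus at least $N-g$ of
the $Q^a$ reach $\partial\Sigma_j$. Their loops are not null-homologous.

If $N\ge g+3$, we get three disjoint barriers as in \eqref{e:order}. Go from
$G^1_j$ to its loop, then along two of the given paths to the loop of $G^3_j$,
and then to $G^3_j$. This path avoids the punctures of $G^2_j$, so it meets
$G_j^2$ at a point of $U$. By Lemma \ref{l:bar}(1), the middle barrier then
contains $U$ and the other two pieces. This contradicts (3) of that lemma.
\end{proof}

\section{A plane through each singular point}

We begin with the points where necks accumulate.

\begin{Pro}\label{p:acc}
Let $y$ be a neck point that is not isolated. Then a subsequence of the
$\Sigma_j$ contains graphs that converge smoothly to a plane through $y$, away
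from $y$ and at most $2g+1$ other points.
\end{Pro}

\begin{proof}
Take $y=0$. Fix $R\ge1$ and a small $\delta$. Let $\eps<\delta/10$ be given by
Lemma \ref{l:spread} with $N=2g+2$, and fix $\eta\ll\eps$.

\step{Trapping part of $\Sigma_j$ in a thin slab}
Take small loops at many distinct points of $B_\eta$. Discard those that are
null-homologous; there are at most $g$ of them. Cut along the rest, and form the
graph whose vertices are the components and whose edges are the loops.

Deleting at most $g$ edges leaves a forest, which can be two-colored. Choose
three vertices of one color that meet edges of the forest and meet no deleted
edge. They are three disjoint pieces, so we get \eqref{e:order}. Rotate to make
the limit planes horizontal.

The loop attached to $G^2_j$ lies between $G^1_j$ and $G^3_j$, away from their
punctures. Remove from $\Sigma_j\cap\{r\le100R\}$ shrinking balls about these
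punctures, and take the component containing this loop. It lies between the two
graphs. By Lemma \ref{l:spread}(1), it reaches $\{r=100R\}$. Hence
$\Sigma_j\cap\{\eps/2\le r\le100R\}$ has a component $Q$ that joins the two
cylinders and lies in $\{|x_3|\le2\eta\}$.

\step{Cutting out the short loops}
We will repeatedly cut $Q$ along a loop of length at most $\eps$ and keep one
side. The \emph{centers} of the current surface are $0$ and a point on each cut
in its boundary. Call the surface \emph{large} if it has a point in $\{r\le2R\}$
at distance at least $\delta$ from all its centers. Initially $Q$ is large.

Suppose that $Q$ has a point $x$ in $\{r\le R\}$, at distance at least $3\delta$
from the centers, with $\inj(x)\le\eps/2$. Cut along the shortest loop at $x$. A
resulting component that is not large must lie in $B_\delta(x)$. It is then
bounded by the new loop alone, so it has positive genus. This leaves two cases.
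\begin{itemize}
\item There is one large component. Keep it. The genus drops, and the number $k$
of boundary cuts goes up by at most two.
\item There are two large components. Keep the one with fewer of the old cuts.
Then $k$ becomes at most $\max\{k,1\}$. By monotonicity, the area drops by at
least $\pi\delta^2/4$.
\end{itemize}
So the process stops, and $k\le2g+1$ throughout.

\step{The last piece contains a graph}
Let $U$ be $D_R$ with disks of radius $3\delta$ about the centers removed. Over
$U$, the final $Q$ has $\inj>\eps/2$ and lies in a slab of width $4\eta\ll\eps$.
By Corollary \ref{c:grad}, it is a union of almost horizontal sheets. By Lemma
\ref{l:spread}(2), it has points over the large component of $U$. A compact
embedded covering is a union of graphs. Now let $R\to\infty$ and $\delta\to0$,
and take a diagonal subsequence.
\end{proof}

Call $P$ a \emph{limit plane} if, away from a closed countable set, it is locally
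a smooth limit of sheets of $\Sigma_j$. A surface \emph{crosses} a plane if the
two meet transversally somewhere. A connected minimal surface that meets a plane
without crossing it lies in that plane. By embeddedness, a smooth limit cannot
cross a limit plane of the same subsequence.

\begin{Lem}\label{l:stleaf}
Each stable leaf $\Gamma$ of $\cL'$ lies in a limit plane of some subsequence.
\end{Lem}

\begin{proof}
Let $\beta$ be a divergent path of finite length in $\Gamma$. It ends at some
$q\in\cS$. Call $\beta$ \emph{removable} if its tail lies in a punctured disk of
$\Gamma$ that extends smoothly across $q$.

Suppose first that $q\in\cSu$. Let $\Gamma_0$ be the component of $B\cap\Gamma$
containing the tail, where $B$ is as in Theorem \ref{t:loc}. Either
$\Gamma_0\subset\Delta_q$, or $\Gamma_0$ lies on one side of $\Delta_q$. In the
second case, singular points $p'$ on that side cannot tend to $q$. Indeed,
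$\Gamma_0$ would lie between $\Delta_q$ and each $\Delta_{p'}$, and
$\Delta_{p'}\to\Delta_q$. So Lemma \ref{l:rem}(1) applies, and $\beta$ is
removable.

Suppose next that $q\in\cSt$ and that (b) of Lemma \ref{l:ext} holds. If $q$ is
not isolated, then the limit disk cannot cross the plane of Proposition
\ref{p:acc}. So $\Gamma$ lies in that plane and we are done. If $q$ is isolated,
then $\beta$ is removable, since the limit disk contains no point of $\cSu$.

We may therefore assume that every non-removable path satisfies (a) of Lemma
\ref{l:ext}. By Lemma \ref{l:few}, these paths have at most $g+2$ endpoints. Fill
in the punctures of the removable paths. The result is injectively immersed by
the maximum principle. It is stable because points have zero capacity, and it is
complete away from a finite set. By Lemma \ref{l:rem}(1), $\Gamma$ is a plane
with a closed countable set removed.
\end{proof}

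\begin{Def}
A \emph{wall} is a plane contained in $X$ that no smooth limit crosses.
\end{Def}

A limit of walls is a wall.

\begin{Pro}\label{p:wall}
Suppose that $\cS\cup Z\ne\emptyset$. After passing to a subsequence, the walls
are parallel, and each stable leaf and each point of $\cS\cup Z$ lies in a wall.
\end{Pro}

\begin{proof}
We claim that each $y\in\cS\cup Z$ is either a non-isolated neck point or lies in
the closure of the union of the stable leaves. For $y\in Z\setminus\cS$ or
$y\in\cSu$, this follows from Lemma \ref{l:cover} and (D2). It then also holds
for an isolated neck point that is a limit of other points of $\cS\cup Z$.

Finally, suppose that $y$ is isolated in $\cS\cup Z$. The area is bounded in a
shell about $y$, and hence in a ball by the first variation formula. Since the
convergence at $y$ is not smooth, Theorem \ref{t:wh} gives a limit through $y$ of
multiplicity at least two. Its leaf is stable by Lemma \ref{l:cover}. This
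proves the claim.

By Proposition \ref{p:acc} and Lemma \ref{l:stleaf}, some subsequence has a limit
plane. Pass to it. All walls, and all limit planes of further subsequences, are
parallel to this plane.

Let $P$ be the parallel plane through a non-isolated neck point or a stable
leaf. The same two results apply to any subsequence. So every subsequence has a
further subsequence for which $P$ is a limit plane. Thus $P$ is a wall. The
claim and taking limits now give the proposition.
\end{proof}

\begin{Lem}\label{l:two}
A wall $P$ contains at most two points of $\cSu$. If there are two, they have
opposite handedness for $j$ large.
\end{Lem}

\begin{proof}
If $p\in P\cap\cSu$, then $\Delta_p\subset P$, so $p$ is isolated in $P\cap\cS$.
All neck points of $P$ are then isolated, since the closed graphs of Proposition
\ref{p:acc} would contradict (D3). So $P\cap\cS$ is closed and countable.

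Suppose that $p,q\in P\cap\cSu$ have the same handedness. Join them by an arc in
$P\setminus\cS$. Given $N$, and for $j$ large, lift a thin band about the arc to
$N$ consecutive sheets. Attach these bands to the disks at $p$ and $q$ given by
(D1). The result is a connected subsurface of $\Sigma_j$ with Euler
characteristic $2-N$.

Its boundary projects to a curve that goes around both $p$ and $q$, and each
circuit moves four sheets in the same direction. So every boundary circle must
use one of the two top or two bottom bands, and there are at most eight such
circles. The genus is therefore at least $(N-8)/2$, which is impossible for $N$
large. Among three points, two would have the same handedness.
\end{proof}

\section{Short cuts}

Let $G_j$ be minimal graphs, with gradient at most one, over the sector
\[
\{1/2\le r\le4,\ -1\le\theta\le7\}
\]
in the universal cover of the punctured plane. They need not close up. Suppose
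that each $G_j$ is contained in $\Sigma_j$ or disjoint from it, and that
$G_j\to G$. Let $K$ be the convex hull of the part of $G$ over
$\{1\le r\le3,\ 0\le\theta\le2\pi\}$. In the phrase ``above $G_j$'' we use the
turn $0\le\theta<2\pi$.

The next lemma says that the part of $\Sigma_j$ above $G_j$ can be closed off
across the hole by curves of bounded length, even when the area is unbounded.

\begin{Lem}\label{l:cut}
Suppose that $K\cap\cSt=\emptyset$, and let $U$ be a neighborhood of $K$. Along a
subsequence, there are a constant $C$, radii $\rho_j\in(1,2]$ and domains
$E_j\subset\Sigma_j\cap\{r\le\rho_j\}$ such that:
\begin{enumerate}
\item Outside $U$, the domain $E_j$ consists of the points above $K$.
\item $\Length(\partial E_j\cap\{r<\rho_j\})\le C$.
\item On $\{r=\rho_j\}$, the domain $E_j$ and the set of points on or above $G_j$
differ by a set of length at most $C$.
\end{enumerate}
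\end{Lem}

\begin{proof}
\step{Case 1: $K$ misses $\cS\cup Z$}
Shrink $U$ to a convex neighborhood in which the areas are bounded. The top of
$K$ is the graph of a concave function $\phi$, which is Lipschitz on $D_2$. Set
\[
E_j=\Sigma_j\cap\{r\le\rho_j,\ x_3\ge\phi+\tau_j\}\,.
\]
By the co-area formula, we can choose $\rho_j$ and a small $\tau_j>0$ so that (2)
and (3) hold.

\step{Case 2: $K$ meets $\cS\cup Z$}
By Proposition \ref{p:wall}, $K$ meets a wall $P$. Then $G$ meets $P$ without
crossing it, so $G\subset P$ and $K$ is a disk in $P$. The singular points of $K$
are at most two ULSC points $p_i$, and they do not lie on $G$. Away from them, the
part of $\Sigma_j$ near $K$ consists of sheets almost parallel to $P$. Take
$\rho_j=2$.

If there are no $p_i$, then each component of $\Sigma_j\cap\{r\le2\}$ is either a
graph over the whole disk or stays away from $P$. Let $E_j$ be the union of the
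components that lie on or above $G_j$.

Otherwise, remove from $D_2$ a small disk about each $p_i$, and slit the rest
along disjoint arcs from these disks to $\partial D_2$. Let $H_j$ be the first
sheet on or above $G_j$ at the point $(r,\theta)=(2,0)$. Since the spirals of
(D3) pass through $P$, this sheet tends to $P$, and it extends over the slit
domain. Let $E_j$ consist of the points on or above $H_j$ over the slit domain,
and the points above $P$ over the small disks.

Crossing a slit moves $H_j$ by two sheets. So (3) holds, and away from the $p_i$
the boundary of $E_j$ consists of two lifts of each slit.

Near $p_i$, the rest of the boundary is a mod $2$ chain that joins the endpoints
of these two lifts. By (D1) and Theorem \ref{t:ca}, these endpoints are also
joined by an arc of bounded length, and the chain and the arc lie in one disk of
$\Sigma_j\cap U$. Together they bound a region in that disk. Replacing $E_j$ by
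its symmetric difference with this region gives (2).
\end{proof}

\part{The leaves are flat: The proof of Theorem \ref{t:flat}}\label{p:flat}

Under the hypothesis of Theorem \ref{t:flat}, $\cS$ is nonempty. Rotate so that
the walls are horizontal. By Proposition \ref{p:wall}, it is enough to show that
$X$ is the union of the walls. In this part we assume that it is not and derive
a contradiction.

\section{A leaf between two walls}

Let $W$ be a component of the complement of the walls that meets $X$. After a
translation, a dilation and possibly a reflection,
\[
W=\{0<x_3<b\}\,,\qquad 2<b\le\infty\,.
\]
Set $P=\{x_3=0\}$ and $M=X\cap W$. The set $W$ misses $\cS$, $Z$ and all stable
leaves. So $M$ is properly embedded in $W$ and has no flat component, and
$\Sigma_j\to M$ smoothly with multiplicity one. By the convex hull property, a
loop in $M$ is contractible if and only if the approximating loops in $\Sigma_j$
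are.

We will apply Lemma \ref{l:cut} to rescalings of $M$. This is legitimate because,
on compact subsets of the rescaled $W$, they are approximated as closely as we
like by an admissible sequence of rescalings of the $\Sigma_j$. The hypothesis
$K\cap\cSt=\emptyset$ then follows from a lower bound for $\inj$ on the rescaled
$M$ near $K$.

Fix a component $L$ of $M$. Let $F\subset P$ be the set of endpoints in $P$ of
paths of finite length in $L$. These points are singular. Alternative (b) of
Lemma \ref{l:ext} cannot occur at them, because $L$ cannot touch $P$. So Lemmas
\ref{l:few} and \ref{l:two} show that $F$ is finite.

\begin{Lem}\label{l:low}
The closure of $L$ meets $P\setminus F$, and $\sup_Lx_3=b$.
\end{Lem}

\begin{proof}
Let $a=\inf_Lx_3$; this infimum is not attained. If the first claim fails, then
$\overline L$ misses $\{x_3=a\}\setminus F$. So there are $z_0$ and $\delta>0$
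such that $L'=L\cap\{x_3\le a+\delta\}$ has no point over $D_\delta(z_0)$ and is
closed in $\RR^3\setminus F$. By \eqref{e:log}, the function
\[
f=(|F|+1)\Big(\log|z-z_0|-\frac{(x_3-a)^2}{\delta^2}\Big)-\sum_{q\in F}\log|x-q|
\]
is superharmonic on $L'$. It is proper and bounded below.

For $\kappa>0$, the minimum of $x_3+\kappa f$ is therefore attained where
$x_3=a+\delta$. Letting $\kappa\to0$ gives $x_3\ge a+\delta$ on $L'$, which is
absurd. If $\sup_Lx_3<b$, the same argument applies upside down with
$F=\emptyset$.
\end{proof}

The two cases of the proof depend on whether or not the following holds:
\begin{enumerate}
\item[(N)] There are non-contractible loops $\gamma_k\subset M$ with
$\min_{\gamma_k}x_3\to0$ and $\Length(\gamma_k)\le C\min_{\gamma_k}x_3$.
\end{enumerate}

\section{When there are small necks near the wall}

Assume (N). We will cut $L$ along curves whose lengths tend to zero.

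\step{Step 1: Choosing the loops}
We claim that there are simple non-contractible loops
$\gamma_k\subset B_{\eps_k}(x_k)$, with $x_k=(z_k,t_k)\in\gamma_k$ and $t_k\to0$,
such that $x_3\ge c\eps_k$ on $\gamma_k$ and, for each fixed $\Lambda$ and $k$
large,
\begin{equation}\label{e:thick}
\inj\ge c'\eps_k\quad\text{on }
M\cap B_{\Lambda\eps_k}(x_k)\cap\{x_3\ge c\eps_k/2\}\,.
\end{equation}
Suppose first that $\inj/x_3$ is bounded below on $M$ near $P$. Then take simple
subloops of the loops in (N), and let $\eps_k$ be their lengths.

Otherwise, choose points $x\in M$ of height $t\to0$ with $\inj(x)/t\to0$. Let
$x_k$ maximize $(t/2-|y-x|)/\inj(y)$ over $y\in M\cap\overline{B}_{t/2}(x)$. Take
the shortest loop at $x_k$, and let $\eps_k$ be its length.

\step{Step 2: A barrier for each loop}
Pass to a subsequence so that the $\gamma_k$ lie in disjoint horizontal slabs. We
also write $\gamma_k$ for the approximating loops in $\Sigma_j$. At most $g$ of
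them are null-homologous, and we discard these. Capping off $\Sigma_j$ gives a
closed surface with at most $4^g$ classes in $H_1$. So, after passing to
subsequences in $j$ and $k$, any two of the loops form the inner boundary of a
subsurface of $\Sigma_j$ once $j$ is large.

Fix $k$, and pair $\gamma_k$ with $\gamma_m$, where $m=m(j)\to\infty$ slowly. The
loop $\gamma_m$ either shrinks to a point $q\in P$ or tends to infinity. Minimize
area as in Lemma \ref{l:bar}, on the side where $\gamma_k$ does not bound.

The minimizers have locally bounded area in $W$, because the $\Sigma_j$ do. So
they subconverge in $W$. Let $\Gamma$ be the component of the limit that is
attached to $\gamma_k$. It is stable, and it is not compact, since $\gamma_k$
does not bound.

No path of finite length in $\Gamma$ ends on $\partial W$. Indeed, $\Gamma$ would
extend smoothly across the endpoint, by \cite{Sc1} away from $q$ and by Lemma
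\ref{l:rem}(1) at $q$. It would then touch a wall without crossing it. Thus
$\Gamma$ is complete with compact boundary. By \cite{FC}, it has finite total
curvature. So it is parabolic, and hence $x_3\ge c\eps_k$ on $\Gamma$.

By Lemma \ref{l:rem}(2), $\Gamma$ contains the graph $G_k$ of a function $v_k$
over $\{|z-z_k|\ge\Lambda\eps_k\}$. It has gradient at most one, starts in
$B_{2\Lambda\eps_k}(x_k)$, and does not cross $M$. By \cite{Sc2},
$v_k=a_k\log r+O(1)$ at infinity. The flux $2\pi a_k$ is at most the length of
$\partial G_k$, so
\begin{equation}\label{e:growth}
0\le a_k\le C\eps_k\,.
\end{equation}

\step{Step 3: The cut}
Rescale about $x_k$ by $1/(2\Lambda\eps_k)$. By \eqref{e:thick}, Lemma \ref{l:cut}
applies. Let $E_k\subset L$ consist of the points on or above $G_k$ outside the
cylinder of that lemma, together with the part of $L$ that the lemma selects
inside. Then
\begin{equation}\label{e:Ek}
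\inf_{E_k}x_3>0\,,\qquad\Length(\partial E_k)\le C\eps_k\,,\qquad
\sup_{\partial E_k}x_3\to0\,.
\end{equation}

\step{Step 4: The $E_k$ exhaust $L$}
Since $L$ is connected and the heights of $\partial E_k$ tend to zero, it is
enough to find a connected set $V\subset L$, with $\inf_Vx_3>0$, that meets $E_k$
for all large $k$.

If $b<\infty$, then $v_k$ is bounded. By the maximum principle, $\sup v_k\to0$. So
any point of $L$ will serve as $V$.

Let $b=\infty$. We claim that there are $\alpha>0$ and points $p_n\in L$ with
$|p_n|\to\infty$ and $x_3(p_n)\ge\alpha\log|p_n|$. Suppose not. Then, outside a
compact subset of $L\cap\{x_3\ge1\}$, we have $r^2\ge e^{x_3}$. There
$f=\log r-e^{-x_3}$ is positive and, by \eqref{e:log}, superharmonic. For each
$\kappa>0$, the function $x_3-\kappa f$ tends to $-\infty$. By the maximum
principle, it is bounded above independently of $\kappa$. So $x_3$ is bounded on
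$L$, contrary to Lemma \ref{l:low}.

By \eqref{e:growth}, for each large $k$ the set $E_k$ contains all but finitely
many $p_n$. Fix one such $k_0$. Let $V$ be the union of $E_{k_0}$ and a compact
connected subset of $L$ that contains $\partial E_{k_0}$.

\step{Step 5: The energy estimate}
Fix a regular value $h\in(0,b)$ and set $u=h-x_3$. Let $f\ge0$ be a smooth
function on $\{0\le x_3\le h\}$ that equals $\log r-x_3^2+h^2$ for $r\ge2$. It is
proper on $E_k\cap\{x_3\le h\}$, by \eqref{e:Ek}, and it is superharmonic for
$r\ge2$.

For $\kappa>0$, the function $v=(u-\kappa f)_+$ has compact support on this set
and vanishes where $x_3=h$. Where $v>0$, we have $\Delta v\ge0$ for $r\ge2$ and
$\Delta v\ge-C\kappa$ for $r\le2$. Integrating by parts gives
\[
\int_{E_k}|\nabla v|^2\le h\,\Length(\partial E_k)+C_k\,\kappa\,.
\]
Let $\kappa\to0$ and then $k\to\infty$. By \eqref{e:Ek} and Step 4, $\nabla x_3$
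vanishes on $L\cap\{x_3<h\}$. This set is nonempty and $L$ is not flat. So (N) is
impossible.

\section{When there are no small necks near the wall}

Assume that (N) fails. Then
\begin{equation}\label{e:noN}
\inj\ge x_3/4\quad\text{on $M$ near $P$}\,.
\end{equation}
Set $d=\min\{1,\dist(z,F)\}$.

\step{Step 1: The low part of $L$ consists of sheets}
If $x\in L$ and $x_3<1$, then $\cB_{d/2}(x)$ is relatively compact in $L$, by the
definition of $F$. We claim that $\inj\ge c\,d$ on $L$ near $P$.

If not, take points with $x_3\to0$ and $\inj/d\to0$. Repeat the maximization used
for \eqref{e:thick}, now in the intrinsic balls of radius $\sqrt{d\cdot\inj}$.
This gives geodesic loops of length $\eps_k\to0$, tending to $P$, along which
$\inj\ge\eps_k/4$. Since (N) fails, their lowest points have height $o(\eps_k)$.

By Corollary \ref{c:grad}, along such a loop $|A|\le C/\eps_k$ and
$|\nabla x_3|\to0$. The curvature vector of a geodesic is normal to the surface.
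So the projection of the loop to $P$ has total curvature tending to zero, apart
from its one corner. It cannot close up, and this proves the claim.

By Corollary \ref{c:grad}, there is $\eps_0>0$ such that the \emph{low part}
$L_0=L\cap\{x_3<\eps_0d\}$ consists of sheets, with
\begin{equation}\label{e:harn}
|\nabla x_3|\le C\,x_3/d\le1/10\,.
\end{equation}

\step{Step 2: Numbering the sheets}
By \eqref{e:harn}, sufficiently low sheets can be continued along any given path
in $P\setminus F$. By Lemma \ref{l:low}, there are arbitrarily low sheets. Since
$L$ is proper in $W$, the points of $L_0$ over any $z\notin F$ therefore form a
decreasing sequence that tends to $P$.

Continuation preserves the order, so a loop acts on the tail of this sequence by
a shift. Let $m_q\in\ZZ$ be the shift around $q\in F$, and let $\theta_q$ be the
polar angle about $q$. There is a smooth function $\nu$ on $L_0$ that increases
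by one from each sheet to the next lower sheet and satisfies
\[
d\nu=\frac1{2\pi}\sum_{q\in F}m_q\,d\theta_q\,.
\]
To define it, number the points over one base point, continue very low sheets
along paths, and count upward. Over a compact subset of $P\setminus F$, the
function $\nu$ is bounded below, and $\nu\to\infty$ if and only if $x_3\to0$.

Fix $\delta_0<1$ so that the disks $D_{2\delta_0}(q)$ are disjoint. Fix a regular
value $h<\eps_0\delta_0$, and set $u=h-x_3$. Let $O\subset L_0$ be the part of
$L\cap\{x_3\le h\}$ that is not over any $D_{\delta_0}(q)$. Let $\sigma_q$ be its
boundary over $\partial D_{\delta_0}(q)$, and let $n$ be the conormal pointing
into $O$.

\step{Step 3: The cuts near $F$}
We claim that, for each $q\in F$,
\begin{equation}\label{e:inner}
\liminf_{t\to\infty}\int_{\sigma_q\cap\{\nu\le t\}}u\,\partial_nu\ge0\,.
\end{equation}
Take $q=0$. Start at the point over $(r,\theta)=(\delta_0,0)$ with
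$t\le\nu<t+1$, and continue its sheet inward along the ray $\theta=0$. Stop at
the first radius $\rho=\rho(t)$ where $x_3=\eps'r$. Here $\eps'\ll\eps_0$ is
chosen so that, by \eqref{e:harn}, the sheet extends in $L_0$ for two turns in
each direction at every radius passed.

We must stop at some $\rho>0$. Suppose not, and continue the sheet in the
direction of $\theta$ in which it does not rise. Each turn starts no higher than
the one before. So we get a solution $0<v\le Cr$ of the minimal surface equation
for all $r<\delta_0$ and all $\theta$ in a half-line.

In the conformal coordinates $(s,\theta)$, with $s=\log(\delta_0/r)$, this is a
uniformly elliptic equation in divergence form on a quadrant. Moser's Harnack
inequality gives $v\ge c^i$ at the point $s=|\theta|=2^i$. This contradicts
$v\le Ce^{-s}$.

Thus $\rho(t)>0$, and $\rho(t)\to0$ as $t\to\infty$. Let $G_t$ be the sheet over
$\{\rho\le r\le\delta_0,\ -1\le\theta\le7\}$. Over $\{r\le8\rho\}$ its height is
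comparable to $\rho$. Rescale by $1/(2\rho)$. By \eqref{e:noN}, Lemma \ref{l:cut}
applies along a subsequence of any sequence $t\to\infty$.

Let $E_t\subset L\cap\{r\le\delta_0,\ x_3\le h\}$ consist of the points on or
above $G_t$ outside the cylinder of that lemma, together with the part that the
lemma selects inside. This is a compact domain. Apart from curves in $\sigma_q$
and in $\{x_3=h\}$, its boundary consists of:
\begin{itemize}
\item curves of total length at most $C\rho$;
\item $|m_q|$ lifts of a segment of the ray $\theta=0$, which lie between the two
edges of one turn of $G_t$.
\end{itemize}
Along all of these, $\int|\nabla x_3|\to0$. Indeed, the lifts have length at most
$C\delta$ over $D_\delta$, and $|\nabla x_3|\to0$ over the rest by
\eqref{e:harn}.

Finally, $E_t\cap\sigma_q$ and $\sigma_q\cap\{\nu\le t\}$ differ by a bounded
number of turns, on which $|\nabla x_3|\to0$. Since
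\[
\int_{\partial E_t}u\,\partial_nu=\int_{E_t}|\nabla u|^2\ge0\,,
\]
we get \eqref{e:inner}.

\step{Step 4: The energy estimate}
Choose $R$ so that $D_R$ contains all the disks $D_{\delta_0}(q)$. On $O$, set
\[
s=\max\{0,\log(r/R)\}\,,\qquad w=\sqrt{\nu^2+s^2}\,.
\]
For $T$ large, let $\eta$ equal $1$ where $w\le T$, equal $\log(T^2/w)/\log T$
where $T\le w\le T^2$, and equal $0$ elsewhere. Then $\eta$ has compact support
in $O$.

We have $|\nabla w|\le C/(1+r)$ on $O$, and the values of $\nu$ over a given point
are distinct and differ by integers. So the energy of $\eta$ is bounded by that
of the usual logarithmic cutoff in the $(\nu,s)$-plane:
\[
\int_O|\nabla\eta|^2\le\frac C{\log T}\,.
\]
On $\sigma_q$ we have $s=0$ and $\nu$ is bounded below. So $\eta^2$ is there an
average of the characteristic functions of the sets $\{\nu\le t\}$ with
$T\le t\le T^2$. Integrating by parts and using \eqref{e:inner} gives
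\begin{align*}
\int_O\eta^2|\nabla u|^2
&=-2\int_O\eta\,u\,\langle\nabla\eta,\nabla u\rangle
-\sum_{q\in F}\int_{\sigma_q}\eta^2u\,\partial_nu\\
&\le\frac12\int_O\eta^2|\nabla u|^2+\frac{Ch^2}{\log T}+o(1)\,.
\end{align*}
Letting $T\to\infty$ shows that $\nabla x_3=0$ on $O$. But $L$ is not flat.

\smallskip
Both cases are impossible, so $X$ is the union of the walls. Taking $\cL$ to be
the set of walls proves Theorem \ref{t:flat}. \qed

\part{The proofs of Theorems \ref{t:mix}, \ref{t:ulsc} and \ref{t:neck}}
\label{p:str}

We now know that $X$ is a union of horizontal walls. In particular, every smooth
limit of pieces of $\Sigma_j$ is horizontal. The remaining theorems all follow
from one lemma about spirals.

\section{A spiral cannot stop}

We will use the following observation twice. Suppose that a spiral over a circle
passes through height $t$ for all large $j$. Then $\{x_3=t\}$ contains a singular
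point over the closed disk that the circle bounds. Otherwise the sheets at that
height would be graphs over the disk and would close up.

Apply this near $p\in\cSu$, using (D3). We find that $\cL$ is a foliation near
$p$ and that each nearby leaf has a singular point near $p$. By (D2), these
points form a transverse Lipschitz curve. By Theorem \ref{t:me}, the curve is
vertical. Hence $\cSu$ is a countable union of vertical segments.

\begin{Lem}\label{l:spiral}
Suppose that $\Sigma_j$ contains sheets that converge to a horizontal annulus
over $\{a<|z-z_0|<a'\}$ and do not close up. Then:
\begin{enumerate}
\item Every horizontal plane contains a singular point over $D_{a'}(z_0)$.
\item $\cSt$ has at most $g$ points.
\end{enumerate}
\end{Lem}

\begin{proof}
Fix a large $H$. Choose $g+3$ radii in $(a,a')$ whose vertical cylinders miss
$\cSu$; this excludes only countably many radii. Over each of these circles,
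follow the spiral up and down for as long as $|x_3|\le H$ and the gradient is
less than one.

Suppose that the gradient reaches one at points $x_j$. The curvature cannot be
bounded near $x_j$, since smooth limits are horizontal. As in Lemma \ref{l:ext},
it follows that $\inj(x_j)\to0$. So the spiral leads to small loops at a point of
its cylinder.

The spirals over the different circles are joined by a radial segment in the
given sheets, and we can choose this segment to avoid the limits of the loops. By
Lemma \ref{l:few}, not all $g+3$ spirals can stop in this way. So, along a
subsequence, one of them runs from height $-H$ to height $H$. This gives (1).

Suppose that there are small loops at $g+1$ distinct points. Each null-homologous
loop cuts off a small subsurface of positive genus. Once these subsurfaces are
removed, the remaining loops outnumber the remaining genus. So some of them form
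the inner boundary of a piece.

Lemma \ref{l:bar} then gives closed graphs $G_j$ that converge to a plane away
from finitely many points. This plane crosses no wall, so it is horizontal. Choose
$H$ larger than its height, and choose the radii to avoid the punctures. A spiral
from $-H$ to $H$ must then cross $G_j$, which is impossible. This gives (2).
\end{proof}

\section{The two structure theorems}

\begin{proof}
(of Theorems \ref{t:mix} and \ref{t:ulsc}.)
Let $p\in\cSu$. By (D3), Lemma \ref{l:spiral} applies to arbitrarily small annuli
about $p$. Hence $\cSt$ has at most $g$ points, which proves Theorem \ref{t:mix}.
Moreover, $\cS$ contains the vertical line through $p$, and so $X=\RR^3$.

All but at most $g$ points of each such line are ULSC. By Lemma \ref{l:two},
there are at most two lines, and two lines have opposite handedness. Away from
$\cS$ the surfaces consist of almost horizontal sheets, and a turn around one
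line moves a sheet by two places. So the even and the odd sheets form the two
multi-valued graphs in ($C_{ulsc}$).

Finally, suppose that $g=0$ and that there is only one line. For $j$ large, any
loop in $B_R\cap\Sigma_j$ can be slid radially along the sheets into a thin tube
about the line. By (D1), nearby points of $\Sigma_j$ in this tube can be joined
within small balls, and loops in these balls are contractible. So the loop can be
contracted step by step, following a contraction of its projection to the line.
By the convex hull property, every component of $B_R\cap\Sigma_j$ is then a disk.
\end{proof}

\begin{proof}
(of Theorem \ref{t:neck}.)
We first prove ($C_{neck}$) for one point $y$, along a subsequence of any given
subsequence. Let $P$ be the horizontal plane through $y$.

\step{When $y$ is not isolated}
Take the graphs of Proposition \ref{p:acc}. Apply Lemma \ref{l:ext} at each
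puncture, and fill in those where (b) holds. The others lie in $\cS$, and by Lemma
\ref{l:few} there are at most $g+2$ of them. When $g=0$, the proposition already
allows only one puncture besides $y$.

\step{When $y$ is isolated}
For $\delta$ small, consider the component of $B_\delta(y)\cap\Sigma_j$ that
contains a small loop at $y$. It reaches $\partial B_\delta(y)$. Leaves other than
$P$ are approximated in $B_\delta(y)$ by disk components. So our component
contains a sheet that converges to an open subset of $P$.

Set $F=\{y\}$. If this sheet cannot be continued along some path in
$P\setminus F$, pass to a subsequence on which it first fails at a point $q$, and
add $q$ to $F$. By Lemma \ref{l:ext}, the lifted path leads to small loops at $q$.
Perturb the earlier paths to avoid $q$, and repeat. By Lemma \ref{l:few}, the
process ends with $|F|\le g+2$.

If the sheet did not close up around some point of $F$, then Lemma \ref{l:spiral}
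would show that $\cS=\cSt$ is finite and yet meets every horizontal plane. So the
sheet gives graphs converging to $P\setminus F$.

\step{One subsequence for all points}
Choose a subsequence that works for a countable dense subset of $\cS$. Given
$y\in\cS$, take points $y_k\to y$ in this subset such that each of their
punctures converges or tends to infinity. In $\Sigma_j$ use the graph belonging
to $y_{k(j)}$, where $k(j)\to\infty$ slowly.
\end{proof}

\begin{Rem}\label{r:genus}
For $g>0$, \cite{CM5} moves a neck point $y$ into $\cSu$ when only genus
concentrates there. This means that the components of $\Sigma_j$ in small balls
about $y$ have connected boundary and are planar away from $y$.

Such a $y$ is an isolated neck point, since a small loop at a nearby point would
bound a disk. It must lie on one of the lines of Theorem \ref{t:ulsc}. Otherwise
it would be isolated in $\cS$. The component containing its small loop would then
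be bounded by one closed, almost horizontal circle, and so would be a graph by
Rad\'o's theorem.

Also, the proof of Lemma \ref{l:spiral}(2) shows that when there are lines, no
collection of small loops gives a barrier. Thus the positive genus statements of
\cite{CM5} follow from those above.
\end{Rem}

\appendix

\section{Stable surfaces}\label{a:stable}

We use Schoen's curvature estimate \cite{Sc1}, and the theorem of \cite{FS} that a
complete stable minimal surface in $\RR^3$ is a plane.

\begin{Lem}\label{l:cover}
Let compact embedded minimal surfaces converge to a lamination of an open set. A
leaf is stable if the surfaces are stable, or if two distinct sheets converge to
it near some point.
\end{Lem}

\begin{proof}
Let $K$ be a compact connected domain in the two-sided cover of the leaf. The
nearby sheets are ordered, and continuing them around a loop in $K$ shifts the
order by an integer. Shifts commute. So sheets converging to the leaf are graphs
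over domains that exhaust the universal abelian cover $\tilde K$.

In the first case $\tilde K$ is a limit of stable surfaces. In the second, the
normalized difference of two sheets converges to a positive Jacobi field on
$\tilde K$. In both cases $\tilde K$ is stable.

The deck group is $\ZZ^m$. Lift a test function from $K$, and cut it off outside
a cube of $N^m$ fundamental domains. The cutoff changes the second variation by
$O(N^{m-1})$. Dividing by $N^m$ shows that $K$ is stable.
\end{proof}

\begin{Lem}\label{l:point}
A simply connected stable minimal surface immersed in $\RR^3\setminus\{0\}$ is
flat if it is complete in the metric $|x|^{-2}ds^2$.
\end{Lem}

\begin{proof}
Let $K$ and $\tilde K$ be the Gauss curvatures of the two metrics. By
\eqref{e:log},
\[
\tilde K=|x|^2(K+\Delta\log|x|)\ge2|x|^2K\,.
\]
So stability gives $-\tilde\Delta+\tilde K\ge0$. By Theorem 2 of \cite{FS}, this
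is impossible for a complete metric on the conformal disk. Hence the surface is
conformally $\mathbf C$. A positive Jacobi field is superharmonic, so it is
constant, and therefore $A=0$.
\end{proof}

\begin{Lem}\label{l:rem}
Let $\Gamma$ be a connected, injectively immersed, stable minimal surface.
\begin{enumerate}
\item Suppose that $\Gamma\subset B_1\setminus\{0\}$ and that each divergent path
of finite length tends to $0$ or to $\partial B_1$. Then the tail of any path that
tends to $0$ lies in a punctured disk of $\Gamma$ that extends smoothly across
$0$. Consequently, if $\Gamma\subset\RR^3$ is complete away from a finite set,
then it is a plane with finitely many points removed.
\item There is a universal $\Lambda$ as follows. Suppose that $\Gamma$ is complete
and noncompact, has nonempty compact boundary in $B_1$, and has $x_3$ bounded
below. Then $\Gamma$ contains a graph over $\{r\ge\Lambda\}$, with gradient at most
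one, that starts in $B_{2\Lambda}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Consider the range where $|x|$ is small in (1), or large in (2). By \cite{Sc1} and
Lemma \ref{l:point}, rescalings of $\Gamma$ by $1/|x|$ are there locally close to
planes. So $|x||A|$ is small, and $|x|^2$ is strictly convex on $\Gamma$.

Let $\Gamma_0$ be a component of $\Gamma$ in this range that reaches its inner
end. Then $|x|^2$ has no critical point on $\Gamma_0$. Otherwise, following the
geodesics from that point would show that $\Gamma_0$ is a disk on which $|x|$ has
an interior minimum. Hence the nearby planes almost pass through $0$. So
$\Gamma_0$ is almost radial, and the gradient flow of $|x|$ identifies its level
curves. Each level curve is locally close to great circles and does not cross
itself. It is therefore either closed, going once around, or a monotone spiral
near one great circle.

\step{Proof of (1)}
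If the level curves are closed, then $\Gamma_0$ is an annulus with density close
to one at $0$. It extends smoothly across $0$ by Allard's theorem.

A spiral accumulates at its two ends on two disjoint closed curves. These lie in
limit surfaces that obey the same estimates, and so are annuli of the kind just
treated. Their extensions meet only at $0$, contrary to the maximum principle.

For the last assertion, fill in the punctures. Stability is preserved, since
points have zero capacity.

\step{Proof of (2)}
By \cite{FC}, $\Gamma$ has finite total curvature. So it is proper and has finitely
many ends. Their limiting normals are vertical, since $x_3$ is bounded below.

Take $\Gamma_0$ unbounded. It is an annulus, and its level curves have total
geodesic curvature close to $2\pi$. By Gauss--Bonnet, $\Gamma_0$ has small total
curvature.

The Gauss map is holomorphic, extends across the end, has image of small area, and
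takes $\partial\Gamma_0$ into a small cap. So its image lies in that cap, which
therefore contains a vertical vector. Thus $\Gamma_0$ is locally a graph with small
gradient. Being embedded with closed level curves, it is a graph.
\end{proof}

\end{document}
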